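\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\proof}{\noindent{\bf Proof:}\par\noindent}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\la{\langle}
\def\ra{\rangle}
\def\vf{\varphi}
\def\tO{\tilde O}

\title{Convex Optimization in Subcubic Time\\ by Dual Centering and Gaussian Prediction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a general convex function of $m$ variables, given by a first-order oracle, can be minimized to high accuracy in less than cubic time. Up to logarithmic factors, our randomized method makes $m^{4/3}$ calls of the oracle and $m^{17/6+o(1)}$ further arithmetic operations. A parameter trades one cost against the other. As a result, the total time is subcubic whenever one call costs $O(m^{\sigma})$ operations with $\sigma<2$. The best cutting-plane methods need $m^3$ operations even for a free oracle. The same bounds hold for the dual problem of Conic Optimization with $m$ variables and an arbitrary cone, given a separation oracle and an interior point. No barrier function is required.

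The method is of predictor-corrector type. The corrector is a new cutting-plane process, which consists only of rank-one updates. The predictor moves a Gaussian distribution towards the current center. One batch of calls, sampled from this distribution, gives either many useful cuts or a safe predictor step. Hence the calls can be grouped in $o(m)$ batches and processed by fast matrix multiplication.
\end{abstract}

\noindent{\bf Keywords:} Convex optimization, conic optimization, arithmetic complexity, cutting-plane methods, predictor-corrector methods, randomized smoothing.

\medskip
\noindent{\bf Mathematics Subject Classification:} 90C25, 90C60, 68Q25

\section{Introduction}

\noindent{\bf Motivation.} A conic problem with $m$ equality constraints has a dual problem with only $m$ variables:
\begin{equation}\label{prob-D}
\max_{y\in\R^m}\{\la b,y\ra:\; c-A^*y\in K^*\}.
\end{equation}
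Nesterov \cite{Asym} argued that the complexity of a method should follow this small problem, and not the size of the cone. He constructed such methods for symmetric cones and asked what can be done for other cones. Recently, Song and Zhang \cite{SZ} found a barrier with parameter nearly linear in $m$ for every semidefinite problem. All these methods need a computable barrier. We study the underlying question without this assumption: how much arithmetic does an $m$-dimensional convex problem require, if only an oracle is available?

So far, the answers came from cutting-plane methods. We omit logarithmic factors. The Ellipsoid Method \cite{NY} makes $m^2$ calls of the oracle and $m^4$ operations. Vaidya \cite{Vai} reached the optimal number of calls, $m$, with one matrix inversion per call. Lee, Sidford and Wong \cite{LSW} reduced the arithmetic to $m^3$. Jiang, Lee, Song and Wong \cite{JLSW} removed the extra logarithms, and gave evidence that $m^2$ operations per call cannot be improved. The obstacle is easy to see. Every answer of the oracle is multiplied by a dense $m\times m$-matrix before the next question can be asked. Linear Optimization has long been below this bound (see \cite{CLS}), but there all constraints are known in advance.

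The goal of this paper is to break the cubic bound for general convex problems. Let $\mathcal M(m,n)$ be the cost of a matrix product with dimensions $m$, $m$, $n$, taken in any order. For every integer $q\in[1,m^{1/6}]$, our method needs
\begin{equation}\label{eq-Main}
\tO(mq^2)\ \mbox{ calls of the oracle and }\ \tO\Big(\frac mq\,\mathcal M(m,q^3)\Big)\ \mbox{ operations}
\end{equation}
(Theorem \ref{th-Main}). It is known that $\mathcal M(m,m^{1/2})=m^{2+o(1)}$; see \cite[Corollary 1.2]{Uzn}, which builds on \cite{OAI}. This gives $m^{4/3}$ calls and $m^{17/6+o(1)}$ operations. The older bound $\mathcal M(m,m^{0.3})=m^{2+o(1)}$ of \cite{LG} already gives $m^{1.2}$ calls and $m^{2.9+o(1)}$ operations. We know of no earlier subcubic method with polylogarithmic dependence on the accuracy.

The result has its limits. The method makes more calls than cutting-plane methods do, and its logarithmic factors are far too large for practice. We count operations with real numbers, not bits. We also use function values, or an interior point. Thus, we claim nothing for the pure feasibility problem treated in \cite{JLSW}.

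Several ingredients are borrowed. The averaging of two sequences comes from fast gradient methods \cite{Fast}. Gaussian smoothing was used for grouping the calls of an oracle in \cite{DBW,BJLLS,ReS}, with bounds polynomial in $1/\epsilon$. Our centering process resembles the active-set method of Wolfe \cite{Wolfe}, and we count its cuts by a determinant, in the spirit of \cite{AV}. We also use the relaxation method \cite{MS}, sample compression \cite{LW}, and delayed low-rank updates as in \cite{CLS}.

\medskip
\noindent{\bf Contents.} In Section \ref{sc-Not}, we state the problem and recall some properties of Gaussian measures. Section \ref{sc-Cent} describes the centering process and bounds its total work. In Section \ref{sc-Batch}, we process one batch of calls. A batch that causes little work gives either a predictor point or a special cut, and special cuts are rare. In Section \ref{sc-Pred}, we prove that a step towards the predictor point decreases the objective at a linear rate. Section \ref{sc-Met} presents the method and the main theorem. In Section \ref{sc-Conic}, we apply it to conic problems and to submodular minimization. Section \ref{sc-Conc} concludes the paper.

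\section{Notations and Generalities}\label{sc-Not}

We denote by $\|\cdot\|$ the Euclidean norm. For $B\succ0$, put $\|z\|_B=\la Bz,z\ra^{1/2}$ and $\|a\|^*_B=\la a,B^{-1}a\ra^{1/2}$. Consider the problem
\begin{equation}\label{prob-F}
f^*=\min_{y\in\R^m}f(y),
\end{equation}
where $f$ is convex and Lipschitz continuous with constant $L$, and has a minimizer $y^*$ with $\|y^*\|\le R$. At a point $y$, the oracle returns an affine function $f_y$ such that
\begin{equation}\label{def-Or}
f_y(\cdot)\le f(\cdot),\qquad f_y(y)\ge f(y)-\chi .
\end{equation}
The answer is a measurable function of $y$. The case $\chi=0$ is the usual oracle, which returns the value and a subgradient.

Arithmetic operations, comparisons, square roots, rounding to an integer, and drawing a standard Gaussian number have unit cost. For accuracy $\epsilon\in(0,LR]$, the notation $\tO$ hides powers of $\ln(2mLR/\epsilon)$. We take $\mathcal M(m,n)\ge m^2$ nondecreasing in $n$.

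After scaling, we assume that $L=R=1$. We also assume that $f$ is not constant. Put
$$
\ell=\ell_0+\lceil\log_2(m/\epsilon)\rceil ,
$$
where $\ell_0$ is a large absolute constant. We use without comment inequalities that hold for all large $\ell$. For a fixed integer $q\in[1,m^{1/6}]$, our parameters are
\begin{equation}\label{def-Par}
\begin{array}{c}
\gamma=\ell^{-2},\quad \mu=\gamma/8,\quad J=2\ell,\quad \Lambda=2^{\lambda}\in[q\ell^6,2q\ell^6),\quad n=\Lambda^3\ell^{12},\\[2mm]
\displaystyle \rho=\frac{\mu}{4(\sqrt m+\ell)},\quad \delta=\frac{\rho}{3\Lambda\ell},\quad \eta=\frac1{\Lambda\ell^6},\quad v_0=\frac{\delta\epsilon}8,
\end{array}
\end{equation}
with integer $\lambda$. Note that $\delta\ge2^{-\ell}$, $\eta\ge2^{-\ell}$, and $3\Lambda\le2^\ell$. We assume that $\chi\le v_0$.

The method works with a {\em target} $\hat f$, which satisfies $|f(0)-\hat f|\le2$. Denote
$$
\vf=f-\hat f,\qquad h_y=f_y-\hat f,\qquad a_y=\nabla h_y .
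$$
We call $h_y$ a {\em minorant}. Since $f$ is Lipschitz continuous, $\|a_y\|\le1$. The target is {\em valid} if $\hat f\ge f^*+\epsilon$. In this case,
\begin{equation}\label{eq-Valid}
h_y(y^*)\le-\epsilon,\qquad y\in\R^m .
\end{equation}

Let $\Phi$ be the standard normal distribution function, and let $g\sim N(0,I)$ in $\R^m$. For a closed set $C$ with $\P\{g\in C\}\ge\frac12$, we have (see \cite{Led})
\begin{equation}\label{eq-Conc}
\P\{{\rm dist}(g,C)>\ell\}\le e^{-\ell^2/2},\qquad \P\{\|g\|>\sqrt m+\ell\}\le e^{-\ell^2/2}.
\end{equation}
For a scalar $Z\sim N(0,s^2)$, we have
\begin{equation}\label{eq-Conv}
\E\,\Phi(\theta+Z)=\Phi\big(\theta/\sqrt{1+s^2}\,\big).
\end{equation}
Finally, Ehrhard's inequality \cite{Ehr} states that $\Phi^{-1}(\P\{g\in C\})$ is concave in the convex set $C$ with respect to Minkowski combinations.

\begin{lemma}\label{lm-Ehr}
Let $\xi$ be a nondegenerate centered Gaussian vector, and let $x\in\R^m$. The function
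\begin{equation}\label{def-F}
F(t,w)=\Phi^{-1}\big(\P\{\vf(x+w+\xi)\le t\}\big)
\end{equation}
is jointly concave, and it is finite for $t>\min\vf$. Let $w$ be a centered Gaussian vector independent of $\xi$. If $\P\{\vf(x+w+\xi)\le t\}\ge\Phi(\theta)$ with $\theta>0$, then $F(t,0)\ge\theta$.
\end{lemma}
\proof
The set $\{(t,w,\xi):\vf(x+w+\xi)\le t\}$ is convex, so concavity follows from Ehrhard's inequality. For $t>\min\vf$, the level set of $\vf$ has interior points and is not the whole space. Hence $F$ is finite. For the last statement, take a supergradient $\beta$ of $F(t,\cdot)$ at zero, and let $s^2$ be the variance of $\la\beta,w\ra$. By (\ref{eq-Conv}),
$$
\Phi(\theta)\le\E\,\Phi(F(t,w))\le\Phi\big(F(t,0)/\sqrt{1+s^2}\,\big).\eqno\Box
$$

\section{Centering without a barrier}\label{sc-Cent}

The corrector keeps a convex function
$$
\Psi(z)=\tfrac12\|z\|^2+\mbox{(sum of terms)}
$$
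and its minimizer, called the {\em center}. Initially there are no terms.

Terms are created by {\em cuts}. A cut has an {\em order} $k\in\{0,\lambda\}$, a {\em normal} $u$, and a {\em slack} $s(z)=\la u,\bar z-z\ra$, where $\bar z$ is the center at the moment of its insertion. It creates $\nu=J-k+1\le3\ell$ terms $\psi_j(s(z))$ of {\em levels} $j=k,\dots,J$, where
$$
\psi_j(s)=2^{-j-1}\big(2^j-s\big)_+^2,\qquad \psi_j(0)=2^{j-1},\quad\psi_j'(0)=-1 .
$$
The center will move continuously. A term of level $j$ is {\em active} until $|s|$ at the center first reaches $2^j$. At this moment, it is {\em frozen}: we replace it forever by its tangent. The tangent is $0$ at $s=2^j$, and it is $-2s$ at $s=-2^j$. Freezing changes neither the center nor $\min\Psi$.

Define
$$
H_k=I+\sum_{\mbox{\scriptsize active terms, }j\ge k}2^{-j}uu^T,\qquad B=I+\sum_{\mbox{\scriptsize all cuts}}uu^T .
$$
Thus, $H_0$ is the Hessian of $\Psi$ at the center. The matrix $B$ never decreases, and
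\begin{equation}\label{eq-HB}
H_\lambda\preceq H_0\preceq2B .
\end{equation}

\begin{equation}\label{met-Ins}
\fbox{\parbox{0.84\textwidth}{
\centerline{\sc Insertion of a Vector $a\ne0$ with Order $k$}\medskip
1. Set $u=\gamma2^{k/2}a/\|a\|^*_{H_k}$, and add the $\nu$ terms of the new cut to $\Psi$.

\smallskip
2. For $\tau$ from $0$ to $1$, follow the minimizer $z(\tau)$ of the function $\Psi(z)+(1-\tau)\nu s(z)$, freezing the terms on the way.
}}
\end{equation}

\noindent
Here $z(0)$ is the old center and $z(1)$ is the new one. The path is piecewise linear:
\begin{equation}\label{eq-Path}
z'(\tau)=-\nu H(\tau)^{-1}u,
\end{equation}
where $H(\tau)$ is the current Hessian. Every break point freezes a term.

\begin{lemma}\label{lm-Ins}
Assume that no term of level $J-1$ was frozen before the insertion. Then all terms of level $J$ stay active, and
\begin{equation}\label{eq-Ins}
0\;\le\;\min\Psi_{\rm old}+\sum_{j=k}^J2^{j-1}-\min\Psi_{\rm new}\;\le\;3\nu^2\gamma^22^k .
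\end{equation}
\end{lemma}
\proof
Here $H_k$ is the matrix before the insertion. Consider the initial part of the path on which every old cut has lost at most one term of level $\ge k$. Each cut had at least two such terms, and their weights $2^{-j}$ form a geometric progression. Hence $H(\tau)\succeq\frac13H_k$ on this part, and
$$
\|z'(\tau)\|_{H_k}\le3\nu\|u\|^*_{H_k}\le\frac9\ell\,2^{k/2}.
$$
Take an old cut, and let $i$ be its lowest level $\ge k$ that is active at $\tau=0$. Its slack starts in $[-2^i,2^i]$ and changes by at most $2^{i/2}\|z(\tau)-z(0)\|_{H_k}<2^i$. So its term of level $i+1$ is not frozen. Thus, the initial part is the whole path.

By (\ref{eq-Path}), the slack of the new cut satisfies $0\le s(z(\tau))\le3\nu\gamma^22^k<2^k$. So its terms stay active. The minimal value in Step 2 equals $\min\Psi_{\rm old}+\sum_j2^{j-1}$ at $\tau=0$, and its derivative is $-\nu s(z(\tau))$. This gives (\ref{eq-Ins}).
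\qed

We use cuts of two kinds. Let $z$ be the current center.
\begin{itemize}
\item A minorant $h$ with gradient $a$ is {\em violated} if $h(z)>-\gamma\|a\|^*_{H_0}$. Inserting its gradient with order $0$ gives an {\em ordinary} cut. For a valid target, this gradient is nonzero by (\ref{eq-Valid}).
\item A {\em special} cut is obtained by inserting, with order $\lambda$, a vector $a\neq0$ such that
\begin{equation}\label{def-Spec}
\la a,z-y^*\ra\ge-\gamma\Lambda^{1/2}\|a\|^*_{H_\lambda},\qquad \|a\|^*_{H_\lambda}\ge2\Lambda^{1/2}\|a\|^*_B .
\end{equation}
\end{itemize}
The second condition says that $H_\lambda$ is much smaller than $B/\Lambda$ in the direction of $a$. This can happen only after terms of level $\lambda$ have been frozen, and a special cut repairs a part of this loss.

The {\em work} of a sequence of insertions is the number of its ordinary cuts plus the sum of $2^j$ over all terms frozen during the sequence.

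\begin{lemma}\label{lm-Count}
Let the target be valid. After inserting $t$ ordinary and $S$ special cuts in any order, no term of level $J-1$ is frozen, and
\begin{equation}\label{eq-Count}
t+\Lambda S\le2m\ell^6,\qquad\mbox{total work}\le3m\ell^6,\qquad\|z\|\le2^\ell .
\end{equation}
\end{lemma}
\proof
Since $2^{J-1}>3m\ell^6$, the bound on the work excludes freezing at level $J-1$. By induction, we can therefore assume that Lemma \ref{lm-Ins} applies to all insertions. Put $W=t+\Lambda S$.

By (\ref{eq-Valid}) and (\ref{def-Spec}), every cut of order $k$ satisfies $s(y^*)\ge-\gamma^22^k$. For an ordinary cut we have more:
\begin{equation}\label{eq-Ord}
s(y^*)\ge\frac{\gamma\epsilon}{\|a\|^*_{H_0}}-\gamma^2\ge\epsilon\|u\|-\gamma^2 .
\end{equation}
Hence, at $y^*$, an active term is at most $2^{j-1}+2\gamma^22^k$, and a frozen term is at most $2\gamma^22^k$.

Split the ordinary cuts into three groups. There are $t_1$ cuts whose term of level $0$ is frozen. Among the others, $t_2$ cuts have $s(y^*)\ge1$, so this term vanishes at $y^*$. The remaining $t_3$ cuts form the third group. We have $\Psi(y^*)\ge\min\Psi+\frac12\|z-y^*\|^2$. Bound the left-hand side term by term, and bound $\min\Psi$ from below by summing (\ref{eq-Ins}). Since $(2\nu+3\nu^2)\gamma^2\le45\ell^{-2}$, we get
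\begin{equation}\label{eq-Bal}
\sum_{\mbox{\scriptsize frozen terms}}2^j+t_2+\|z-y^*\|^2\;\le\;E:=1+90\ell^{-2}W .
\end{equation}
In particular, $t_1+t_2\le E$.

The cuts of the third group have $\|u\|\le2/\epsilon$ by (\ref{eq-Ord}). Let $G$ be the sum of $I$ and the matrices $uu^T$ over those of them inserted so far. Then $G\preceq H_0$ at all times. So each of these cuts multiplies $\det G$ by at least $1+\gamma^2$, and
$$
(1+\gamma^2)^{t_3}\le(1+4t_3/\epsilon^2)^m .
$$
This implies $t_3\le m\ell^6$.

It remains to count the special cuts. Call a cut {\em lost} if its term of level $\lambda$ is frozen at the end of the sequence. The number $r$ of lost cuts satisfies $\Lambda r\le E$ by (\ref{eq-Bal}). Define $\bar B$ in the same way as $B$, but omitting the lost cuts. At all times,
$$
\bar B\preceq B,\qquad\bar B\preceq\Lambda H_\lambda .
$$
Consider $\Theta=\ln\det B-\ln\det\bar B\ge0$, which is initially zero. Every normal has $(\|u\|^*_B)^2\le2\gamma^2$ just before its insertion, by (\ref{eq-HB}) or (\ref{def-Spec}). Thus, a lost cut increases $\Theta$ by at most $2\gamma^2$. Any other cut changes $\Theta$ by
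$$
\ln\big(1+(\|u\|^*_B)^2\big)-\ln\big(1+(\|u\|^*_{\bar B})^2\big)\le0 .
$$
For a special cut, $\|u\|^*_B\le\gamma/2$ and $\|u\|^*_{\bar B}\ge\gamma$, so this change is at most $-\gamma^2/2$. Hence $(S-r)/2\le2r$, that is, $S\le5r$.

Altogether, $W\le m\ell^6+6E$. This gives $W\le2m\ell^6$ and $E\le m\ell^6$. The other two bounds follow from (\ref{eq-Bal}).
\qed

Next, we show that the center moves only by the square root of the work.

\begin{lemma}\label{lm-Move}
Let a sequence of ordinary insertions with work at most $q$ move the center from $z_0$ to $z_1$. Assume that no term of level $J-1$ was frozen before. Then, with the matrix $H_\lambda$ taken at the beginning of the sequence,
\begin{equation}\label{eq-Move}
\|z_1-z_0\|_{H_\lambda}\le\gamma\Lambda^{1/2}.
\end{equation}
\end{lemma}
\proof
Since $q<\Lambda$, the sequence freezes no term of level $\ge\lambda$. Call a cut {\em touched} if it is new or if the sequence freezes one of its terms. For a touched cut, put $\omega=2^i$, where $i$ is its lowest active level at the end. Its slack stays in $[-\omega,\omega]$ during the sequence, and $\sum\omega\le2q$.

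Let $\Psi_0$ and $\Psi_1$ be the initial and the final function. By (\ref{eq-Ins}),
$$
\Psi_1(z_1)\le\Psi_0(z_0)+\sum_{\mbox{\scriptsize new terms}}2^{j-1}.
$$
Obtain $\tilde\Psi$ from $\Psi_0$ by replacing each old term that the sequence freezes by its tangent at $z_0$. Then $z_0$ minimizes $\tilde\Psi$. The initially active terms of level $\ge\lambda$ are quadratic on $[z_0,z_1]$. Hence,
$$
\tilde\Psi(z_1)\ge\Psi_0(z_0)+\tfrac12\|z_1-z_0\|^2_{H_\lambda}.
$$

Let us compare the two functions at $z_1$. The tangent at $z_0$ of a replaced term has value at most $2^{j+1}\le\omega$ at $z_0$, and slope at most $2$ in absolute value. So it is at most $5\omega$ at $z_1$. The same term in $\Psi_1$ is at least $-2\omega$. A new term, active or frozen, is at least $2^{j-1}-3\omega$ at $z_1$. Every cut has at most $3\ell$ terms. Therefore,
$$
\tfrac12\|z_1-z_0\|^2_{H_\lambda}\le7\cdot3\ell\sum\omega\le42\ell q\le\tfrac12\gamma^2\Lambda.\eqno\Box
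$$

\section{One batch of calls}\label{sc-Batch}

Besides the center, the method keeps a point $x$. Let $z_0$, $B$, $H_\lambda$ be the center and the matrices at the beginning of an iteration. We draw independent points
\begin{equation}\label{def-Sample}
y_1,\dots,y_n\;\sim\;N\big(x+\delta(z_0-x),\;\rho^2B^{-1}\big)
\end{equation}
and call the oracle at all of them. Write $h_i=h_{y_i}$ and $a_i=a_{y_i}$.

The {\em correction} inserts violated minorants from this batch, one at a time and with repetitions allowed. It stops when none of them is violated, or when its work exceeds $q$. If it ends with no violated minorant and with work at most $q$, we call it {\em quiet}.

Consider a quiet correction. Let $z_1$ and $B_+$ be the final center and matrix, and let $u_1,\dots,u_{q'}$, $q'\le q$, be the new normals. Each insertion at most doubles $B$, so
\begin{equation}\label{eq-BPlus}
B\preceq B_+=B+\sum_ju_ju_j^T\preceq2^qB .
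\end{equation}
For $a_i\ne0$, put $\hat h_i=h_i/\|a_i\|^*_{B_+}$. Constant minorants are not violated, and we ignore them. (If all minorants are constant, we take $\hat z=z_0$ below.) By (\ref{eq-HB}),
\begin{equation}\label{eq-Marg}
\hat h_i(z_1)\le-\gamma/\sqrt2\le-4\mu .
\end{equation}

We would like to move $x$ towards $z_1$. However, the batch describes the function only near its own mean, and $z_1$ can be far from $z_0$ in the norm of $B$. So we look for a closer point with a similar property:
\begin{equation}\label{prob-Aux}
\min_{\|z-z_0\|_B\le\Lambda}\;\max_i\;\hat h_i(z).
\end{equation}
We solve this problem and its dual with duality gap at most $\mu$. This gives one of two objects.
\begin{itemize}
\item[(A)] A point $\tilde z$ with $\|\tilde z-z_0\|_B\le\Lambda$ and $\hat h_i(\tilde z)\le-\mu$ for all $i$.
\item[(B)] A convex combination $\bar h$ of the functions $\hat h_i$, with gradient $a$, such that
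$$
\bar h(z_0)-\Lambda\|a\|^*_B\ge-2\mu .
$$
\end{itemize}

\begin{lemma}\label{lm-Spec}
Let the target be valid. In case {\rm(B)}, the vector $a$ is nonzero and satisfies (\ref{def-Spec}) for the state at the beginning of the iteration.
\end{lemma}
\proof
By (\ref{eq-Move}) and (\ref{eq-Marg}),
$$
\gamma\Lambda^{1/2}\|a\|^*_{H_\lambda}\ge\la a,z_0-z_1\ra=\bar h(z_0)-\bar h(z_1)\ge\Lambda\|a\|^*_B+2\mu .
$$
So $a\neq0$, and the second inequality in (\ref{def-Spec}) holds. Since $\bar h(y^*)\le0$, we also have $\la a,z_0-y^*\ra\ge-2\mu\ge-\gamma\Lambda^{1/2}\|a\|^*_{H_\lambda}$.
\qed

In case (A), we replace $\tilde z$ by a point with a short description.

\begin{equation}\label{met-Rel}
\fbox{\parbox{0.84\textwidth}{
\centerline{\sc Predictor Point}\medskip
1. Let $c_j$ be the integer nearest to $\la u_j,\tilde z-z_0\ra$, $j=1,\dots,q'$.\\
Set $\hat z=z_0+B_+^{-1}\sum_jc_ju_j$.

\smallskip
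2. While $\hat h_i(\hat z)>-\mu/2$ for some $i$, set $\hat z:=\hat z-\frac\mu2B_+^{-1}\nabla\hat h_i$.
}}
\end{equation}

\begin{lemma}\label{lm-Comp}
Procedure (\ref{met-Rel}) makes at most $16\Lambda^2/\mu^2$ steps, and $\|\hat z-z_0\|_B\le3\Lambda$. With probability at least $1-e^{-\ell^2}$, the batch has the following property. If a predictor point is produced, then the set
\begin{equation}\label{def-Bad}
\mathcal B=\big\{y:\;h_y(\hat z)>-\tfrac\mu2\|a_y\|^*_{B_+}\big\}
\end{equation}
has measure at most $\eta$ in the distribution (\ref{def-Sample}).
\end{lemma}
\proof
After Step 1, we have $B_+(\tilde z-\hat z)=B(\tilde z-z_0)+\sum_j\theta_ju_j$ with $|\theta_j|\le\frac12$. Hence $\|\tilde z-\hat z\|_{B_+}\le\Lambda+\frac12\sqrt q\le2\Lambda$. In Step 2, $\la\nabla\hat h_i,\hat z-\tilde z\ra\ge\mu/2$. So every step decreases $\|\tilde z-\hat z\|^2_{B_+}$ by at least $\mu^2/4$. This proves the first two claims.

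Put $k=16\Lambda^2/\mu^2$. Given the initial state and the batch, the pair $(B_+,\hat z)$ can be recovered from the following description:
\begin{itemize}
\item the list of at most $q$ indices inserted by the correction;
\item the integers $c_j$, which satisfy $|c_j|\le2^q\Lambda$ by (\ref{eq-BPlus});
\item the list of at most $k$ indices used in Step 2.
\end{itemize}
The recovery uses only the points of the batch with these indices. The number of descriptions is at most $(n+1)^{q+k}(2^{q+2}\Lambda)^q=\exp(O(\Lambda^2\ell^5))$.

Fix a description, and condition on the points it uses. This fixes the set $\mathcal B$. If its measure exceeds $\eta$, then all the other points avoid it with probability at most $e^{-\eta(n-q-k)}\le\exp(-\Lambda^2\ell^6/2)$. But the set $\mathcal B$ actually produced contains no point of the batch. The union bound completes the proof.
\qed

\section{Gaussian predictor step}\label{sc-Pred}

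We measure progress by the values of $\vf$ on the distribution $N(x,\rho^2B^{-1})$. Their mean is not suitable, since we know nothing on the set $\mathcal B$. A single quantile is not suitable either, since it can lose probability of order $\eta$ at every step. Therefore, we control a whole range of quantiles. Put
$$
v_1=v_0e^{3\ell},\qquad\theta(v)=2+\frac1{3\ell}\ln\frac v{v_0}\in[2,3],\quad v\in[v_0,v_1].
$$
Note that $v_1\ge2^{\ell+2}$.

\begin{definition}
A pair $(x,B)$ has {\em height} $\tau$ if $Y\sim N(x,\rho^2B^{-1})$ satisfies
\begin{equation}\label{def-Height}
\P\{\vf(Y)\le\tau+v\}\ge\Phi(\theta(v)),\qquad v\in[v_0,v_1].
\end{equation}
\end{definition}

A closed convex set of Gaussian measure above $\frac12$ contains the mean. Thus, (\ref{def-Height}) implies
\begin{equation}\label{eq-Value}
\vf(x)\le\tau+v_0 .
\end{equation}
By Lemma \ref{lm-Ehr}, the pair keeps its height when $B$ increases. By (\ref{eq-Conc}), the initial pair $(0,I)$ has height $4$.

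\begin{lemma}\label{lm-Pred}
Let $(x,B)$ have height $\tau\ge\epsilon$. Let $\hat z$ be a predictor point whose set (\ref{def-Bad}) has measure at most $\eta$. Put
$$
x_+=x+\delta(\hat z-x),\qquad\tau_+=(1-\delta/2)\tau,
$$
and assume that $\|x_+\|\le2^{\ell+1}$. Then $(x_+,B_+)$ has height $\tau_+$.
\end{lemma}
\proof
{\bf 1.} Let us couple the old and the new distribution. By (\ref{eq-BPlus}), there are a matrix $T$ and a diagonal matrix $0\prec D\preceq I$, with at most $q$ diagonal entries different from one, such that
$$
TT^T=\rho^2B^{-1},\qquad TD^2T^T=\rho^2B_+^{-1}.
$$
For $g\sim N(0,I)$, put $D_1=(1-\delta)I+\delta D$ and
$$
Y=x+Tg,\qquad\zeta=TDg,\qquad Y_+=(1-\delta)Y+\delta(\hat z+\zeta)=x_++TD_1g .
$$

Use the coordinates in which the distribution (\ref{def-Sample}) is standard. Then $Y_+\sim N(d,D_1^2)$, where $\|d\|=\delta\|\hat z-z_0\|_B/\rho\le1/\ell$. Its density is at most $(1-\delta)^{-q}\le2$ times the density of $N(d,I)$. The ratio of the latter to the standard density has $L_\ell$-norm $\exp((\ell-1)\|d\|^2/2)\le\frac32$. By H\"older's inequality,
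$$
\P\{Y_+\in\mathcal B\}\le3\eta^{1-1/\ell}\le6\eta .
$$

Let $h$ be the minorant at $Y_+$, let $a$ be its gradient, and put $\alpha=\rho\|a\|^*_{B_+}$. By (\ref{eq-Conc}), outside an event of probability $7\eta$ we have both $Y_+\notin\mathcal B$ and $\|\zeta\|_{B_+}=\rho\|g\|\le\mu/4$. Then $h(\hat z+\zeta)\le-\frac\mu{4\rho}\alpha$. Since $h$ is affine, (\ref{def-Or}) gives
\begin{equation}\label{eq-Step}
\vf(Y_+)+\kappa\alpha\le U:=(1-\delta)\vf(Y)+v_0,\qquad\kappa:=\frac{\delta\mu}{4\rho}=\frac1{96\Lambda\ell^3}.
\end{equation}
As $\delta\tau/2\ge4v_0$, condition (\ref{def-Height}) implies
\begin{equation}\label{eq-U}
\P\{U\le\tau_++v-3v_0\}\ge\Phi(\theta(v)),\qquad v\in[v_0,v_1].
\end{equation}

{\bf 2.} Since $D_1\succeq D$, we can write $Y_+=x_++w+\xi$, where $w$ and $\xi$ are independent centered Gaussian vectors, and $\xi$ has covariance $\rho^2B_+^{-1}$. Define $F$ by (\ref{def-F}) at the point $x_+$. We need to prove that
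$$
\Delta(v):=F(\tau_++v,0)-\theta(v)\ge0,\qquad v\in[v_0,v_1].
$$

By (\ref{eq-Step}) and (\ref{eq-U}) with $v=v_0$,
$$
\P\{\vf(Y_+)\le\tau_+-2v_0\}\ge\Phi(2)-7\eta\ge0.95 .
$$
Hence $\Delta$ is finite and continuous, and the event $\mathcal S=\{F(\tau_+-2v_0,w)\ge0\}$ has probability at least $0.9$. Taking $v=2v_0$ instead, we get
$$
\P\{\vf(Y_+)\le\tau_++v_0\}\ge\Phi\Big(2+\frac{\ln2}{3\ell}\Big)-7\eta\ge\Phi(2).
$$
So $\Delta(v_0)\ge0$ by Lemma \ref{lm-Ehr}. Also $\Delta(v_1)\ge0$, because $\|\xi\|\le1$ with probability at least $\Phi(3)$, and then $\vf(x_++\xi)\le2^{\ell+2}\le v_1$.

{\bf 3.} Assume that $\Delta$ has a negative minimum. It is attained at an interior point $v$. Put $t=\tau_++v$ and $\theta=\theta(v)$. Take a supergradient of $F$ at $(t,0)$. By the minimality of $v$, its first component equals $\theta'(v)=1/(3\ell v)$. Since $F(t,0)<\theta$, for some vector $\beta$ we have
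\begin{equation}\label{eq-Plane}
F(t',w)\le\theta+\frac{t'-t}{3\ell v}+\la\beta,w\ra\qquad\mbox{for all }t',\,w .
\end{equation}

Condition on a value of $w$ for which $\mathcal S$ holds. By (\ref{eq-Conc}), with probability at least $1-\eta$ there is a point $y$ such that $\vf(y)\le\tau_+-2v_0$ and $\|Y_+-y\|_{B_+}\le\rho\ell$. Then
$$
\vf(Y_+)\le h(Y_+)+v_0\le\vf(y)+\ell\alpha+v_0\le\tau_++\ell\alpha .
$$
If, in addition, (\ref{eq-Step}) holds and $U\le t$, then
$$
\vf(Y_+)\le\tau_++\min\{\ell\alpha,\;v-\kappa\alpha\}\le t-\frac{\kappa v}{2\ell}.
$$
Outside $\mathcal S$, the inequalities (\ref{eq-Step}) and $U\le t$ still give $\vf(Y_+)\le t$. Put $Z=\la\beta,w\ra$ and $\sigma=\kappa/(6\ell^2)=\ell\eta/576$. From (\ref{eq-U}) and (\ref{eq-Plane}), we obtain
\begin{equation}\label{eq-Contra}
\Phi(\theta)-8\eta\le\E\,\Phi(\theta+Z-\sigma\mathbf 1_{\mathcal S}).
\end{equation}

If the variance of $Z$ is at least one, then by (\ref{eq-Conv}) the right-hand side is at most $\Phi(\theta/\sqrt2)\le\Phi(\theta)-0.01$. Otherwise, the event $\mathcal S\cap\{|Z|\le1\}$ has probability at least $\frac12$. Then the right-hand side is at most
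$$
\E\,\Phi(\theta+Z)-\tfrac12\sigma\Phi'(4)\le\Phi(\theta)-\tfrac12\sigma\Phi'(4).
$$
For large $\ell$, both bounds contradict (\ref{eq-Contra}).
\qed

\section{Predictor-corrector method}\label{sc-Met}

We can now assemble the method for a fixed target $\hat f$.

\begin{equation}\label{met-Main}
\fbox{\parbox{0.84\textwidth}{
\centerline{\sc Predictor-Corrector Method with Gaussian Batches}\medskip
{\bf Initialization.} Set $\Psi(z)=\frac12\|z\|^2$, $x=0$, and $\tau=4$.

\smallskip
{\bf Iteration} (repeat while $\tau>\epsilon$).

\smallskip
a) Draw the batch (\ref{def-Sample}), call the oracle, and run the correction.

\smallskip
b) {\bf If} the correction is not quiet, {\bf then} keep its cuts and go to the next iteration.

\smallskip
c) {\bf Else} solve problem (\ref{prob-Aux}).

\smallskip
\hangindent=2em\hangafter=0
{\bf Case (B).} Undo the correction, and insert the vector $a$ with order $\lambda$.

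\smallskip
\hangindent=2em\hangafter=0
{\bf Case (A).} Keep the new cuts. Compute $\hat z$ by (\ref{met-Rel}). Set $x:=x+\delta(\hat z-x)$ and $\tau:=(1-\delta/2)\tau$.

\smallskip
{\bf Output:} the point $x$.
}}
\end{equation}

\noindent
We abort the method if one of the bounds (\ref{eq-Count}) fails after an insertion, or if a constant minorant is violated. By Lemmas \ref{lm-Count} and \ref{lm-Spec}, this never happens for a valid target.

\begin{lemma}\label{lm-Cost}
For any target, method (\ref{met-Main}) makes $\tO(m/q)$ iterations. It can be implemented in $\tO\big(\frac mq\mathcal M(m,q^3)\big)$ operations.
\end{lemma}
\proof
An iteration of type b) adds more than $q$ to the total work. An iteration of type (B) adds a special cut. By (\ref{eq-Count}), there are $\tO(m/q)$ iterations of these two types. The number of iterations of type (A) is at most
$$
\lceil2\delta^{-1}\ln(4/\epsilon)\rceil=\tO(q\sqrt m)\le\tO(m/q).
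$$

Let the rows of a matrix $V$ be the coordinate vectors, the normals of all cuts, and the gradients of the current batch. There are $\tO(m)$ rows. We maintain the vector $Vz$ and the three matrices
\begin{equation}\label{eq-Gram}
VH_0^{-1}V^T,\qquad VH_\lambda^{-1}V^T,\qquad VB^{-1}V^T .
\end{equation}
Appending the rows of a new batch costs $\tO(\mathcal M(m,q^3))$, since $n=\tO(q^3)$. Generating the batch has the same cost. Indeed, the vector $B^{-1}(g+\sum_ug_uu)$ has covariance $B^{-1}$, where $g\sim N(0,I)$, the $g_u$ are independent standard normal numbers, and the sum is taken over all cuts. Appending a special normal, or saving and restoring the state, costs $\tO(m^2)$.

Call an insertion or a freezing an {\em event}. The total number of events is $\tO(m)$. This includes the undone ones, of which there are at most $q$ per iteration. An event changes $H_0$, $H_\lambda$, $B$ by multiples of $uu^T$, where $u$ is proportional to a row of $V$. By the Sherman--Morrison formula, each matrix in (\ref{eq-Gram}) gets a rank-one correction formed from one of its own columns.

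We store these corrections in factored form. We add them to the matrices, by one matrix product, after every $q$ events and at the end of each iteration. These products cost $\tO(\frac mq\mathcal M(m,q))$ in total. Between them, one column can be computed in $\tO(mq)$ operations, and the diagonals are updated directly. One column gives the direction (\ref{eq-Path}) and the velocities of all slacks, and hence the next break point. The vector $Vz$ and the diagonal of the first matrix show which minorants are violated. So all events cost $\tO(m^2q)\le\tO(m^3/q)$ further operations.

Problem (\ref{prob-Aux}) depends only on the values $\hat h_i(z_0)$ and on the Gram matrix of the gradients with respect to $B^{-1}$. A Cholesky factorization reduces it to at most $n$ variables. By (\ref{eq-BPlus}), each $\hat h_i$ varies on the ball by at most $2^{q+1}\Lambda$. Discard the functions that are below the largest value at $z_0$ by more than twice this bound, and subtract this largest value from the others. A standard primal-dual path-following method \cite{NN} then reaches the gap $\mu$ in
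$$
\tO(n^{3.5}q)=\tO(q^{11.5})\le\tO(m^2)
$$
operations. Finally, the steps of (\ref{met-Rel}) are done with the Gram matrix for $B_+^{-1}$, in $\tO(n\Lambda^2)$ operations. Forming $\tilde z$, $a$, or $\hat z$ explicitly costs $\tO(m^2)$.
\qed

\begin{theorem}\label{th-Main}
There is an absolute constant $c_0>0$ with the following property. Let the oracle (\ref{def-Or}) have error $\chi\le c_0\epsilon^2/(mLR)$, and let $q\in[1,m^{1/6}]$ be an integer. Then a randomized method finds a point $x$ with $f(x)-f^*\le\epsilon$, with probability at least $1-\epsilon/(2mLR)$. It uses
$$
\tO(mq^2)\ \mbox{ calls of the oracle and }\ \tO\Big(\frac mq\,\mathcal M(m,q^3)\Big)\ \mbox{ further operations.}
$$
\end{theorem}
\proof
Let $L=R=1$. We prove the statement with accuracy $13\epsilon$, which is enough after rescaling $\epsilon$. Since $\delta\ge2^{-\ell}$, the assumption on $\chi$ ensures $\chi\le v_0$.

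Consider one run of (\ref{met-Main}) with a valid target. Assume that all its batches have the property stated in Lemma \ref{lm-Comp}. All centers have norm at most $2^\ell$, and $B\succeq I$. So all predictor points, and hence all points $x$, have norm at most $2^{\ell+1}$.

The pair $(x,B)$ has height $\tau$ at the start. Iterations of types b) and (B) only increase $B$, and Lemma \ref{lm-Pred} covers type (A). So the pair has height $\tau$ after every iteration. By (\ref{eq-Value}), the output satisfies $f(x)\le\hat f+2\epsilon$.

Call a run {\em successful} if it ends with a point $x$ such that $f_x(x)\le\hat f+2\epsilon$. In this case, $f(x)\le\hat f+3\epsilon$. We have shown that a run with a valid target is successful.

Now we search for the target. We keep a number $f_-\le f^*+\epsilon$, and a number $f_+$ that bounds from above the value at a stored point. Initially, the stored point is the origin, and $f_\pm=f_0(0)\pm1$. While $f_+-f_->12\epsilon$, we run the method with $\hat f=\frac12(f_-+f_+)$. After a success, we store its output and set $f_+=\hat f+3\epsilon$. Otherwise, we set $f_-=\hat f$.

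Each run multiplies $f_+-f_-$ by at most $\frac34$. After $O(\ell)$ runs, the stored point has accuracy $13\epsilon$. The total number of batches is at most $2^{2\ell}$. So the probability that one of them fails the property of Lemma \ref{lm-Comp} is at most $2^{2\ell}e^{-\ell^2}\le2^{-\ell}$. The cost is given by Lemma \ref{lm-Cost}, with $n=\tO(q^3)$ calls per iteration.
\qed

Since $\mathcal M(m,q^3)=m^{2+o(1)}$ for $q\le m^{1/6}$ by \cite{Uzn}, we get the following bounds.

\begin{corollary}\label{cor-Time}
Problem (\ref{prob-F}) can be solved with $\tO(m^{4/3})$ calls of the oracle and $\tO(m^{17/6+o(1)})$ operations. If one call costs $O(m^\sigma)$ operations with $\sigma<2$, then the total time is
\begin{equation}\label{eq-Time}
\tO\big(m^{3-\vartheta+o(1)}\big),\qquad\vartheta=\min\Big\{\frac16,\frac{2-\sigma}3\Big\}.
\end{equation}
\end{corollary}
\proof
Take $q=\lfloor m^{1/6}\rfloor$ for the first statement, and $q=\lfloor m^\vartheta\rfloor$ for the second one.
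\qed

Cutting-plane methods need $\tO(m^{1+\sigma}+m^3)$ operations. Thus, (\ref{eq-Time}) is better for every $\sigma<2$, that is, whenever the cubic term dominates their cost.

\section{Conic problems and submodular functions}\label{sc-Conic}

Let us return to problem (\ref{prob-D}), with an arbitrary closed convex cone $K^*$. Denote its feasible set by $Q$. A {\em separation oracle} either confirms that $y\in Q$, or returns a vector $p\ne0$ with $\la p,z\ra\le\la p,y\ra$ for all $z\in Q$. A separation oracle for $K^*$ gives one for $Q$ at the cost of applying $A^*$ and $A$. We place the origin at a known interior point.

\begin{theorem}\label{th-Conic}
Let $\|b\|=1$, and let
$$
\{y:\|y\|\le r\}\subseteq Q\subseteq\{y:\|y\|\le R\}.
$$
Then, for $\epsilon\le R$, a feasible $\epsilon$-solution of problem (\ref{prob-D}) can be found with probability at least $1-\epsilon/(mR)$, within the bounds of Theorem \ref{th-Main} and Corollary \ref{cor-Time}. The calls are calls of the separation oracle, and $\tO$ hides powers of $\ln(2mR^2/(r\epsilon))$.
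\end{theorem}
\proof
Let $\pi(y)=\min\{\tau\ge0:y\in\tau Q\}$, and put
$$
f(y)=-\la b,y\ra+R\,(\pi(y)-1)_+ .
$$
This function is convex, with $L=1+R/r$. If $\tau\ge\max\{1,\pi(y)\}$, then $y/\tau\in Q$ and
\begin{equation}\label{eq-Rad}
-\la b,y/\tau\ra=-\la b,y\ra+(\tau-1)\la b,y/\tau\ra\le-\la b,y\ra+R(\tau-1).
\end{equation}
Hence $f$ attains its minimum on $Q$, and $-f^*$ is the optimal value of (\ref{prob-D}).

For $y\in Q$, take $f_y(z)=-\la b,z\ra$. For $y\notin Q$, bisection on $[1,\|y\|/r]$ gives $\tau_1<\pi(y)\le\tau_2$ with $R(\tau_2-\tau_1)\le\chi$. It also gives a vector $p$ that separates $y/\tau_1$ from $Q$. Then $\la p,y\ra>0$, and $\pi(z)\ge\tau_1\la p,z\ra/\la p,y\ra$ for all $z$. So the function
$$
f_y(z)=-\la b,z\ra+R\Big(\tau_1\frac{\la p,z\ra}{\la p,y\ra}-1\Big)
$$
satisfies (\ref{def-Or}). By (\ref{eq-Count}) and (\ref{eq-Conc}), all query points have norm at most $2^{\ell+2}R$, except with probability $2^{-\ell}$. Thus, one bisection takes $\tO(1)$ calls.

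Apply Theorem \ref{th-Main} with accuracy $\epsilon/2$. If the result $x$ is infeasible, replace it by $x/\tau_2$. By (\ref{eq-Rad}), this loses at most $\chi\le\epsilon/2$.
\qed

\begin{example}\rm
Let $G$ be an integer-valued submodular function on the subsets of $\{1,\dots,m\}$, with $G(\emptyset)=0$ and $|G|\le M$. Its Lov\'asz extension $\hat G$ is convex on $\R^m$ \cite{Lov}. A subgradient is computed by one sorting and $m$ evaluations of $G$, and its entries are at most $2M$ in absolute value. Minimize
$$
f(y)=\hat G(y)+2M\min_{z\in[0,1]^m}\|y-z\|_1
$$
with accuracy $\frac12$. Projection onto the cube does not increase $f$, and the best level set of the projected point minimizes $G$. Thus, up to powers of $\ln(mM)$, we need $m^2q^2$ evaluations and $m^{3+o(1)}/q$ operations. The weakly polynomial method of \cite{LSW} needs $m^2$ evaluations and $m^3$ operations. So the problem is solved in subcubic time whenever one evaluation costs $O(m^{\sigma})$ operations with $\sigma<1$.
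\qed
\end{example}

\section{Conclusion}\label{sc-Conc}

We close with a summary and two open questions.

{\bf 1.} A convex problem with $m$ variables can be solved to high accuracy with $m^{17/6+o(1)}$ operations and $m^{4/3}$ calls of the oracle,up to logarithmic factors. For any fixed $\beta>0$, the arithmetic remains subcubic with only $m^{1+\beta}$ calls. This covers the dual problem of Conic Optimization for every cone with a separation oracle, once an interior point is known.

{\bf 2.} The gain comes from the interaction of two processes. The corrector has a total budget of $\tO(m)$ units of work. The predictor needs only $\tO(q\sqrt m)$ steps. Every batch either spends about $q$ units of the budget, or pays for one step.

{\bf 3.} We do not know whether subcubic arithmetic is compatible with the optimal number $\tO(m)$ of calls. In our proof, the loss comes from the size $\tO(q^3)$ of the batch. A factor $q^2$ is needed for describing the predictor point, and a factor $q$ for making the exceptional set small. We also do not know whether the exponent $17/6$ can be reduced to the exponent of matrix multiplication, as in Linear Optimization.

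\begin{thebibliography}{99}\small

\bibitem{AV} D.S. Atkinson and P.M. Vaidya. A cutting plane algorithm for convex programming that uses analytic centers. {\em Mathematical Programming} 69 (1995), 1--43.

\bibitem{BJLLS} S. Bubeck, Q. Jiang, Y.T. Lee, Y. Li, and A. Sidford. Complexity of highly parallel non-smooth convex optimization. {\em NeurIPS} (2019).

\bibitem{ReS} Y. Carmon, A. Jambulapati, Y. Jin, Y.T. Lee, D. Liu, A. Sidford, and K. Tian. ReSQueing parallel and private stochastic convex optimization. {\em FOCS} (2023).

\bibitem{CLS} M.B. Cohen, Y.T. Lee, and Z. Song. Solving linear programs in the current matrix multiplication time. {\em Journal of the ACM} 68 (2021).

\bibitem{DBW} J.C. Duchi, P.L. Bartlett, and M.J. Wainwright. Randomized smoothing for stochastic optimization. {\em SIAM Journal on Optimization} 22 (2012), 674--701.

\bibitem{Ehr} A. Ehrhard. Sym\'etrisation dans l'espace de Gauss. {\em Mathematica Scandinavica} 53 (1983), 281--301.

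\bibitem{JLSW} H. Jiang, Y.T. Lee, Z. Song, and S.C.-W. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. {\em STOC} (2020).

\bibitem{Led} M. Ledoux. {\em The Concentration of Measure Phenomenon}. AMS, 2001.

\bibitem{LSW} Y.T. Lee, A. Sidford, and S.C.-W. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. {\em FOCS} (2015).

\bibitem{LG} F. Le Gall. Faster algorithms for rectangular matrix multiplication. {\em FOCS} (2012).

\bibitem{LW} N. Littlestone and M. Warmuth. Relating data compression and learnability. Technical report, University of California, Santa Cruz, 1986.

\bibitem{Lov} L. Lov\'asz. Submodular functions and convexity. In {\em Mathematical Programming: The State of the Art}, Springer, 1983, 235--257.

\bibitem{MS} T.S. Motzkin and I.J. Schoenberg. The relaxation method for linear inequalities. {\em Canadian Journal of Mathematics} 6 (1954), 393--404.

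\bibitem{NY} A.S. Nemirovsky and D.B. Yudin. {\em Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.

\bibitem{Fast} Yu. Nesterov. A method of solving a convex programming problem with convergence rate $O(1/k^2)$. {\em Soviet Mathematics Doklady} 27 (1983), 372--376.

\bibitem{Asym} Yu. Nesterov. Asymmetric long-step primal-dual interior-point methods with dual centering. arXiv preprint, March 2025.

\bibitem{NN} Yu. Nesterov and A. Nemirovskii. {\em Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.

\bibitem{OAI} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, October 2026.

\bibitem{SZ} Z. Song and R. Zhang. A matrix Lee--Sidford barrier and faster semidefinite programming. arXiv:2611.30757 (2026).

\bibitem{Uzn} P. Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494 (2026).

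\bibitem{Vai} P.M. Vaidya. A new algorithm for minimizing convex functions over convex sets. {\em Mathematical Programming} 73 (1996), 291--341.

\bibitem{Wolfe} P. Wolfe. Finding the nearest point in a polytope. {\em Mathematical Programming} 11 (1976), 128--149.

\end{thebibliography}

\end{document}
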